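\documentclass[10pt,twoside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:undec}}
\newtheorem*{introB}{Theorem \ref{thm:equiv}}
\newtheorem*{introC}{Theorem \ref{thm:high}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remarque}[theo]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Sy{\mathcal{S}}
\def\e{\varepsilon}
\def\p{\partial}
\def\Heis{\mathrm{Heis}}

\begin{document}

\title{On the undecidability of link-homotopy in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether two closed oriented surfaces embedded in the $4$--sphere are link-homotopic, even for a fixed number of components of fixed genera. It is also undecidable whether a surface-link is link-homotopic to a ribbon one.
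The proof associates to any Diophantine equation two explicit surface-links, which are link-homotopic exactly when the equation has an integer solution; the solution is read along a circle of double points of the homotopy.
We then extend the construction to all higher dimensions. The Habegger--Lin algorithm for classical links thus has no analogue for codimension two submanifolds of $S^m$, for any $m\ge 4$.
\end{abstract}

\maketitle

\section{Introduction}

Two embeddings of a disconnected manifold are \emph{link-homotopic} if one can be deformed into the other through maps that keep the images of different components apart. This relation is due to J.~Milnor \cite{Milnor}, and it was designed to make the classification of links a tractable problem. For circles in $3$--space it succeeds. Milnor treated links with up to three components and J.~Levine those with four \cite{Levine}. Then N.~Habegger and X.-S.~Lin gave an algorithm which decides whether two arbitrary links are link-homotopic \cite{HL}; see \cite{KoMi} for an implementation.
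\medskip

In higher dimensions, the known results in codimension two suggest an equally tame picture. A.~Bartels and P.~Teichner proved that any link of $2$--spheres in $S^4$ is link-homotopically trivial \cite{BT}, and the same holds for spheres of higher dimension \cite{Bartels,BPT}. Pairs of disjoint immersed $2$--spheres are classified by Kirk's invariant, by a theorem of R.~Schneiderman and Teichner \cite{ST}. Ribbon tori were classified by B.~Audoux, P.~Bellingeri, J.-B.~Meilhan and E.~Wagner \cite{ABMW}. Audoux, Meilhan and Wagner then showed that every $2$--string link is link-homotopic to a ribbon one, and deduced that these objects are classified by Milnor invariants \cite{AMW}; this was extended to punctured spheres in \cite{AMY2}.

What these results leave out is the case of general closed surfaces of positive genus. It is raised for tori in \cite[Rem.~1.2]{AMW}, and link-homotopy invariants in arbitrary genus have since been constructed in \cite{AMY1,Marcic}. We prove that, in arbitrary genus, there is no effective classification.

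\begin{introA}
There is a closed oriented surface $M$ for which neither of the following can be decided by an algorithm:
\begin{itemize}
\item whether two given embeddings of $M$ in $S^4$ are link-homotopic;
\item whether a given embedding of $M$ in $S^4$ is link-homotopic to a ribbon one.
\end{itemize}
\end{introA}

\noindent In particular, no computable sequence of invariants classifies surface-links up to link-homotopy (see Corollary \ref{cor:inv}).

Isotopy of high-dimensional knots has long been known to be undecidable \cite{NW,GGS}, because knot groups can be very complicated. This source of difficulty is absent here. Link-homotopy only retains a finitely generated nilpotent quotient of the link group, in which the word, conjugacy and membership problems are solvable. The difficulty is instead arithmetic. Given a system $\Sy$ of Diophantine equations, we build two explicit surface-links $L_\Sy$ and $L'_\Sy$, of which the first is ribbon and has nilpotent group, and we prove the following.

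\begin{introB}
For any system $\Sy$, the following are equivalent:
\begin{enumerate}
\item $\Sy$ has a solution;
\item $L'_\Sy$ is link-homotopic to $L_\Sy$;
\item $L'_\Sy$ is link-homotopic to a ribbon surface-link;
\item $L'_\Sy$ is homotopically slice.
\end{enumerate}
\end{introB}

\noindent The last condition means that the components bound disjoint singular handlebodies in the $5$--ball. Theorem \ref{thm:undec} then follows from the negative answer to Hilbert's tenth problem.
\medskip

Let us describe the mechanism. In the trace of a link-homotopy, a component may intersect itself along a circle. Such a circle identifies two loops drawn on this component, so these loops are conjugate, by some element $g$, in the complement of the other components. Thus $g$ conjugates one element of the peripheral subgroup to another. In a nilpotent group this is a system of polynomial equations in $g$ and in the two loops, and we choose the peripheral subgroup so that it encodes $\Sy$. Next, the circle of double points is surrounded by a $3$--torus. We exhibit a cohomology class of degree $3$ which vanishes on this $3$--torus unless $g$ provides a solution of $\Sy$, but which cannot vanish on the complement of a link-homotopy from $L'_\Sy$ to $L_\Sy$, once the ends are suitably capped. Conversely, from a solution we build the required circles in an abstract spin $5$--manifold, which we turn into $S^4\times[0,1]$ by surgery.

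This last step follows the method of Cochran \cite{Cochran} and Bartels--Teichner \cite{BT}. Encodings of Diophantine equations in nilpotent groups go back to Roman'kov \cite{Romankov}, and Hilbert's tenth problem was used in \cite{CKMVW} to show that the extension problem for continuous maps is undecidable.
\medskip

A spinning construction carries the result to every higher dimension.

\begin{introC}
For every $m\ge 4$, there is a closed oriented $(m-2)$--manifold whose embeddings in $S^m$ cannot be compared up to link-homotopy by any algorithm.
\end{introC}

\begin{remarque}
Some authors regard a link as a map, and others, as in \cite{AMY1}, also allow reparametrizations of the source by diffeomorphisms preserving the components and their orientations. All our statements hold with either convention. Our links are built by explicit rules from a finite list of words. They may be given to an algorithm as locally flat piecewise linear embeddings with rational vertices or, for $m=4$, as broken surface diagrams.
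\end{remarque}

\begin{remarque}
The surface $M$ has components of large genus, because the unknowns are stored in a peripheral subgroup of large rank. We do not settle the case where all components are tori.
\end{remarque}

Section \ref{sec:prelim} contains the definitions, a description of the complement of a generic link map, and a criterion for link-homotopy. The links $L_\Sy$ and $L'_\Sy$ are defined in Section \ref{sec:construction}. Theorems \ref{thm:equiv} and \ref{thm:undec} are proved in Section \ref{sec:main}, and Section \ref{sec:high} deals with higher dimensions.

\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and oriented, homology has integer coefficients, $I=[0,1]$, and $[a,b]=aba^{-1}b^{-1}$.

\subsection{(Ribbon) surface-links}\label{sec:ribbon}

A \emph{link map} is a continuous map under which distinct components of the source have disjoint images, and a \emph{link-homotopy} is a homotopy through link maps. A \emph{surface-link} is an embedding $L$ of a closed surface $M$ in $S^4$; we also write $L$ for its image. A \emph{link concordance} is a link map $M\times I\to S^4\times I$ such that the preimage of $S^4\times\{i\}$ is $M\times\{i\}$ for $i=0,1$.

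\begin{theo}[{\cite[Thm.~5]{BT}}]\label{thm:BT}
For any closed surface $M$, the two ends of a link concordance $M\times I\to S^4\times I$ are link-homotopic.
\end{theo}

\begin{defi}
A surface-link is \emph{ribbon} if it is obtained from a trivial link of $2$--spheres by surgery along embedded $1$--handles. It is \emph{homotopically slice} if it extends to a link map from a disjoint union of $3$--dimensional handlebodies to $B^5$, which sends interior to interior.
\end{defi}

Ribbon surface-links bound disjoint embedded handlebodies in $B^5$, so they are homotopically slice. The latter property is unaffected by link-homotopies and reparametrizations.

Let $O$ be a trivial link of $2$--spheres, bounding disjoint $3$--balls. Its group is free on meridians, and we denote by $O_a$ the component with meridian $a$. For a word $w$ in the meridians, a \emph{$w$--handle on $O_a$} is an orientation-compatible $1$--handle with both feet on $O_a$, whose core crosses the balls as prescribed by the letters of $w$. Handles are always taken pairwise disjoint. We use two standard facts, see \cite{Boyle}.
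\begin{itemize}
\item Surgery along a $w$--handle on $O_a$ adds the relation $[a,w]=1$ to the group.
\item Let $L_a$ be the component obtained from $O_a$. The belt circles of the handles bound disks, so the map from $\pi_1(L_a\times S^1)$ to the link group, induced by the boundary of a tubular neighborhood, factors through the product of a free group with $\Z$. Its image, the \emph{peripheral subgroup} of $L_a$, is generated by $a$ and the words of the handles on $O_a$.
\end{itemize}

\subsection{Complements of generic link maps}\label{sec:generic}

Let $F\colon Z\to P$ be a smooth link map between compact manifolds, with $P$ connected and $\dim P=\dim Z+2$. We assume that $F^{-1}(\p P)=\p Z$ and that $F$ is a neat embedding near $\p Z$. Let $E\subset P$ be the compact set of points which have at least three preimages, or a preimage where $F$ is not an immersion. We call $F$ \emph{generic} if:
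\begin{itemize}
\item $E$ and $F^{-1}(E)$ have codimension at least $5$ and $3$, respectively;
\item apart from a subset of codimension at least $4$ in $Z$, each point of $F^{-1}(E)$ is the only preimage of its image, and $F$ is there the product of Whitney's cross-cap $\R^3\to\R^5$ with an identity map;
\item over $P\setminus E$, the double points of $F$ are transverse.
\end{itemize}
By multijet transversality \cite{GG}, this is achieved by an arbitrarily small perturbation, which need not change $F$ on collars where it is already an embedding.

Suppose that $F$ is generic. We set $W=P\setminus F(Z)$ and, for each component $Z_a$ of $Z$, we set $W_a=W\cup F(Z_a)$. The double points form a closed submanifold $D$ of codimension $4$ in $P\setminus E$. Its preimage $\widetilde D$ is a double cover of $D$, and has codimension $2$ in $Z^\circ=Z\setminus F^{-1}(E)$. By general position:
\begin{itemize}
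\item all meridians of $Z_a$ are conjugate in $\pi_1(W)$, and filling in components amounts to killing their meridians;
\item $H_2(P,W)$ is free, with a basis given by one meridian disk for each component.
\end{itemize}
The \emph{Clifford torus} at a point of $D$ is the product of small meridians of the two sheets. Along a loop in $\widetilde D$, the two sheets have oriented, hence trivial, normal bundles. The Clifford tori thus sweep out a map from a $3$--torus to $W$, which we call a \emph{Clifford $3$--torus}.

\begin{defi}
Let $K\colon M\hookrightarrow S^m$ be a codimension two embedding of a closed manifold, with $m\ge4$. A \emph{singular extension} of $K$ is a generic link map $F\colon Z\to P$ such that:
\begin{itemize}
\item $P$ is a ball containing $S^m$ as a concentric sphere, or a product of $S^m$ and an interval containing $S^m$ as a level;
\item $F$ is transverse to $S^m$, with $F^{-1}(S^m)=M$ and $F|_M=K$;
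\item each component $Z_a$ contains exactly one component $M_a$ of $M$, and $\pi_1(M_a)\to\pi_1(Z_a)$ is onto.
\end{itemize}
\end{defi}

Fix a singular extension and let $X=S^m\setminus K$, so that $X\subset W$. We have $H_k(P)=0$ for $k=1,2,3$. Hence $H_1(W)$ is free on the meridians and, by excision, the boundary map
\[
\bigoplus\nolimits_a H_{k+1}(W_a,W)\cong H_{k+1}(P,W)\longrightarrow H_k(W)
\]
is onto for $k=2,3$. We denote by $H_k(W)_a$ the image of the $a$th summand. Taking transverse preimages defines a homomorphism $F^!\colon H_{k+1}(W_a,W)\to H_{k-1}(Z_a)$.

\begin{lemme}\label{lem:homology}
Modulo classes coming from $X$:
\begin{enumerate}
\item every element of $H_2(W)_a$ is a sum of Clifford tori of $Z_a$;
\item if $H_2(M_a)\to H_2(Z_a)$ is onto, every element of $H_3(W)_a$ is a sum of Clifford $3$--tori of $Z_a$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $k\in\{2,3\}$, and let $c$ be a relative $(k+1)$--cycle of $(W_a,W)$ in general position. It misses $E$, and $F^!c$ is a $(k-1)$--cycle in $Z^\circ$. In both cases, $F^!c$ is homologous in $Z_a$ to a cycle of $M_a$. The normal disk bundle of $K$ over this cycle has its boundary in $X$. Subtracting it from $c$, we may assume that $F^!c$ bounds a $k$--chain in $Z_a$.

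We may further assume that it bounds in $Z^\circ$. For $k=2$, this is general position. For $k=3$, the chain meets $F^{-1}(E)$ transversally in finitely many cross-cap points. For each of them, add to $c$, with the appropriate sign, the boundary of a small $5$--disk transverse to $E$. This does not change the class of $c$, and it changes $F^!c$ by a small $2$--sphere around the point, which removes the intersection.

Next, we make $c$ disjoint from $D$. For $k=2$, there is nothing to do. For $k=3$, let $D_0$ be a component of $D$, with preimage $\widetilde D_0$. Each point of $c\cap D_0$ gives two points of $F^!c\cap\widetilde D_0$, both with the same sign as this point. Hence $2\,c\cdot D_0=F^!c\cdot\widetilde D_0=0$. The intersection points can thus be cancelled in pairs by tubing $c$ along arcs of $D$. This takes place away from $E$, so $F^!c$ still bounds in $Z^\circ$.

Now $F$ embeds $Z^\circ\setminus\widetilde D$ as a closed submanifold of $P\setminus(E\cup D)$. By the Thom isomorphism, $\p c$ is homologous in $W$ to its normal circle bundle over $F^!c$. Likewise, since $F^!c$ bounds in $Z^\circ$, it is homologous in $Z^\circ\setminus\widetilde D$ to the normal circle bundle of $\widetilde D$ over a $(k-2)$--cycle of $\widetilde D$. So $\p c$ is a sum of Clifford tori if $k=2$, and of Clifford $3$--tori if $k=3$.
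\end{proof}

The next lemma is a form of the well-known invariance of Milnor's reduced group; compare \cite{FT,BT}.

\begin{lemme}\label{lem:retraction}
Suppose that each meridian has abelian normal closure in $\pi_1(X)$. Then $\pi_1(X)\to\pi_1(W)$ has a retraction.
\end{lemme}

\begin{proof}
For every pair $\nu,\nu'\in\pi_1(W)$ of conjugates of a same meridian, attach a $2$--cell to $W$ along $[\nu,\nu']$. Let $\Pi$ be the fundamental group of the resulting space. Both $\pi_1(X)$ and $\Pi$ are generated by finitely many abelian normal subgroups, so both are nilpotent by Fitting's theorem. The map $\pi_1(X)\to\Pi$ is an isomorphism on $H_1$, hence is onto.

The group $H_2(\Pi)$ is generated by the image of $H_2(W)$ and by one torus for each attached cell. By Lemma \ref{lem:homology}, it is therefore generated by the image of $H_2(X)$ and by tori spanned by two conjugates of a meridian. Any two such conjugates lift to conjugates of the same meridian in $\pi_1(X)$, and these commute. So $H_2(\pi_1(X))\to H_2(\Pi)$ is onto. By Stallings' theorem \cite{Stallings}, the map $\pi_1(X)\to\Pi$ induces isomorphisms on all lower central quotients. It is thus an isomorphism, and its inverse gives the retraction.
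\end{proof}

\subsection{A criterion for link-homotopy}

The following adapts the surgery argument of \cite{Cochran} and \cite[\S~4]{BT}.

\begin{prop}\label{prop:criterion}
Let $L,L'\colon M\hookrightarrow S^4$ be surface-links. Let $P$ be a connected spin cobordism from $S^4$ to $S^4$, and let $F\colon M\times I\to P$ be a generic link map with ends $L$ and $L'$ and with complement $W$. If $\pi_1(S^4\setminus L)\to\pi_1(W)$ has a retraction, then $L$ and $L'$ are link-homotopic.
\end{prop}

\begin{proof}
Set $X=S^4\setminus L$. The image of $F$ is a subpolyhedron, so $\pi_1(W)$ is finitely generated, and the kernel of the retraction is normally generated by finitely many elements. We kill them by surgeries on circles in $W$, framed so that $P$ remains spin. Then $\pi_1(X)\to\pi_1(W)$ is an isomorphism. It follows that $P$ is simply connected, since $\pi_1(X)\to\pi_1(P)$ is onto and factors through $\pi_1(S^4)$.

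The meridians are independent in $H_1(W)$, so $H_2(P,W)\to H_1(W)$ is injective and $H_2(W)\to H_2(P)$ is onto. By Hopf's exact sequence, $H_2(X)$ surjects onto $H_2(\pi_1(W))$, which is the quotient of $H_2(W)$ by the spherical classes. As $H_2(X)$ maps to zero in $H_2(P)$, every class of $H_2(P)$ is represented by a sphere in $W$. This sphere can be embedded by general position, and its normal bundle is trivial because $P$ is spin. Surgery on it leaves $P$ spin and changes neither $F$ nor $\pi_1(W)$, so the argument can be repeated.

Cap off $P$ with two balls. By \cite[\S~5]{KM}, a closed simply connected spin $5$--manifold can be turned into a homotopy sphere by a finite sequence of surgeries on $2$--spheres, in which only the homology class of each successive sphere is prescribed. By the above, all these surgeries can be done in $W$. A homotopy $5$--sphere is diffeomorphic to $S^5$ \cite[\S~9]{hcob} so, by the disk theorem, $P$ becomes diffeomorphic to $S^4\times I$ relative to its boundary. The map $F$ is now a link concordance, and Theorem \ref{thm:BT} applies.
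\end{proof}

\section{Any Diophantine system defines a pair of surface-links}\label{sec:construction}

We first translate a system of equations into a question about conjugates of a subgroup in a nilpotent group. We then realize this subgroup as a peripheral subgroup.

\subsection{Systems and lattices}

\begin{defi}
A \emph{system} in $p\ge3$ variables is a finite set $\Sy$ of integral quadratic forms on $\Z^p$. A \emph{solution} of $\Sy$ is a common zero $\xi\in\Z^p$ such that $\xi_1=\xi_2=\xi_3=1$.
\end{defi}

Any polynomial equation over $\Z$ can be put in this form: introduce new unknowns for the monomials until all equations have degree at most two, and homogenize with $\xi_1$. The Davis--Putnam--Robinson--Matiyasevich theorem \cite{Matiyasevich} provides a polynomial equation with a parameter, such that the set of values of the parameter for which it has an integer solution is not computable. We thus have the following.

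\begin{theo}\label{thm:H10}
There is an integer $p$ such that no algorithm decides whether a system in $p$ variables has a solution.
\end{theo}

Fix a system $\Sy$ in $p$ variables. Let
\[
R=\Z[\e_0,\dots,\e_p]/(\e_0^2,\dots,\e_p^2)\qquad\text{and}\qquad t_i=1+\e_i\in R^\times .
\]
For $u=(u_0,\dots,u_p)\in\Z^{p+1}$, we write $t^u=\prod_i t_i^{u_i}=\prod_i(1+u_i\e_i)$. For $f\in R$, we denote by $f(0)$ its constant term, by $\p_if$ the coefficient of the monomial $\e_i$, and by $\overline f$ the result of setting $\e_i=0$ for all $i\notin\{1,2,3\}$.

Let $V$ be the free $R$--module with basis $e_1,\dots,e_p$. It contains $\Z^p$, and is a free abelian group of rank $s=p\,2^{p+1}$. For $r=(r_1,\dots,r_p)\in V$, set $\psi(r)=r_1(0)$. A bilinear form $b(u,v)=\sum b_{ij}u_iv_j$ on $\Z^{p+1}\times\Z^p$ defines a linear form $\widehat b(r)=\sum b_{ij}\,\p_ir_j$ on $V$, and
\begin{equation}\label{eq:shift}
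\widehat b(t^ur)=\widehat b(r)+b\big(u,r(0)\big).
\end{equation}
Let $\B$ be the set of the following bilinear forms:
\begin{itemize}
\item[(a)] $\sum_{1\le i\le j}c_{ij}u_iv_j$, for each quadratic form $\sum_{1\le i\le j}c_{ij}\xi_i\xi_j$ of $\Sy$;
\item[(b)] $u_iv_1-u_1v_i$, for $2\le i\le p$;
\item[(c)] $(u_i-u_1)v_1$, for $i\in\{0,2,3\}$.
\end{itemize}
Setting $y=t_1t_2t_3$, we define a subgroup of $V$ by
\[
\Lambda=\big\{\,r\in V\ \big|\ \widehat b(r)=0\text{ for all }b\in\B,\text{ and }\overline{r_1}\in\Z+\Z y\,\big\}.
\]
It contains $\Z^p$, and generators for it can be computed from $\Sy$ by linear algebra.

\begin{lemme}\label{lem:arith}\mbox{}
\begin{enumerate}
\item If $\xi$ is a solution of $\Sy$, then $r\in\Lambda$ and $t^ur\in\Lambda$ for each of the two pairs
\[
(r,u)=\big(\xi,(1,\xi_1,\dots,\xi_p)\big)\quad\text{and}\quad(r,u)=\big(e_1-\xi,(1,0,\dots,0)\big).
\]
\item If $r\in\Lambda$ and $t^ur\in\Lambda$ for some $r,u$ with $u_0\,\psi(r)\neq0$, then $\Sy$ has a solution.
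\end{enumerate}
\end{lemme}

\begin{proof}
(1) For both pairs, $r$ is in $\Z^p$ and all forms of $\B$ vanish at $(u,r)$. Moreover $\overline{t^ur_1}$ equals $y$ for the first pair and $0$ for the second. The claim follows from \eqref{eq:shift}.

(2) Set $v=r(0)$, so that $v_1\ne0$. By \eqref{eq:shift}, all forms of $\B$ vanish at $(u,v)$. The forms (c) show that $u_0,u_1,u_2,u_3$ are equal to a same nonzero integer $q$. The forms (b) give $v=\frac{v_1}{q}(u_1,\dots,u_p)$. The forms (a) then show that $(u_1,\dots,u_p)$ is a common zero of $\Sy$. It remains to prove that $q=\pm1$, for then $q\,(u_1,\dots,u_p)$ is a solution.

Let $\e=\e_1+\e_2+\e_3$. In $\Q\otimes R$, the elements $1,\e,\e^2,\e^3$ are independent, and $y^k=\sum_{j\le3}k^j\e^j/j!$ for all $k\in\Z$. By the Vandermonde determinant, any four distinct powers of $y$ are independent. Now $\overline{r_1}=c_0+c_1y$ with $c_0+c_1=v_1\neq0$, and $c_0y^q+c_1y^{q+1}$ lies in $\Z+\Z y$. So the exponents $0,1,q,q+1$ are not distinct, which forces $q=\pm1$.
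\end{proof}

\subsection{A nilpotent group}

Let $N$ be the free abelian group on $x$ and $z$. We let $t_0$ act on $N$ by $x\mapsto xz$ and $z\mapsto z$, and we let the other $t_i$ act trivially. Define
\[
G=(V\times N)\rtimes\Z^{p+1},
\]
where $\Z^{p+1}$ has basis $t_0,\dots,t_p$ and acts on $V$ by multiplication. In $G$ we have $z=[x^{-1},t_0]$, and from now on $z$ also denotes this word. The group $G$ is generated by
\[
\A=\{t_0,\dots,t_p,\ e_1,\dots,e_p,\ x\}.
\]
Each element of $\A$ has abelian normal closure. This is clear for $e_j$ and $x$, and for $t_i$ it holds because $(t_i-1)^2$ acts as zero on $V\times N$. In particular, $G$ is nilpotent.

We need two cohomology classes of $G$. The first is the exponent sum of $e_1$. It extends the map $\psi$ defined above, and we denote it by $\psi\in H^1(G)$. For the second, we kill $V$ and $t_1,\dots,t_p$ to map $G$ onto the Heisenberg group $\Heis=N\rtimes\langle t_0\rangle$. This is the group of a circle bundle of Euler number $\pm1$ over a torus, so $H_2(\Heis)\cong\Z^2$ has a basis given by the tori spanned by $(x,z)$ and by $(t_0,z)$. Let $\eta\in H^2(\Heis)$ take the value $1$ on the first torus and $0$ on the second. We keep the notation $\eta$ and $\psi$ for all pull-backs of these classes.

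\subsection{The two surface-links}\label{sec:links}

Start with a trivial link of $2p+3$ spheres $O_a$, indexed by $\A$ and by one more letter $\mu$. Choose words $h_1,\dots,h_s$ in the $t_i$ and $e_j$, possibly empty, which represent generators of $\Lambda$. Let $J$ be the ribbon surface-link obtained by attaching one handle for each word in the following table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l}
\text{sphere}&\text{words}\\ \hline
O_{t_i}& \text{all }t_j;\quad\text{all }[t_i,e_j];\quad z\text{ if }i=0,\text{ and }x\text{ if }i\ne0\\
O_{e_j}& \text{all }t^ue_lt^{-u}\text{ with }u\in\{-1,0,1\}^{p+1};\quad z;\quad \mu\text{ if }j=1,\text{ and }x\text{ if }j\ne1\\
O_x& z;\quad e_1;\quad h_1,\dots,h_s\\
O_\mu& \text{all elements of }\A\setminus\{e_1\}
\end{array}
\]

\begin{lemme}\label{lem:group}
The group of $J$ is $G\times\Z$, where the second factor is generated by $\mu$.
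\end{lemme}

\begin{proof}
All the relations given by the handles hold in $G\times\Z$, so the group of $J$ maps onto it. We now work in the group of $J$. There, $\mu$ is central and the $t_i$ commute. The subgroup $\langle x,z\rangle$ is abelian. It is normalized by $t_0^{\pm1}$ and centralized by all other generators.

Since $t_i$ commutes with $[t_i,e_j]$, we have $t_i^ke_jt_i^{-k}=[t_i,e_j]^ke_j$ for all $k\in\Z$. This element lies in the subgroup generated by $e_j$ and $t_ie_jt_i^{-1}$. Treating one index $i$ at a time, we see that each $t^ue_jt^{-u}$ lies in the subgroup generated by the $s$ elements of this form with $u\in\{0,1\}^{p+1}$. These commute with one another by the second line of the table.

Together with $x$, $z$ and $\mu$, these $s$ elements thus generate an abelian normal subgroup. They map to a basis of $V\times N\times\Z$, and the quotient is generated by the commuting elements $t_i$. Hence the map to $G\times\Z$ is injective.
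\end{proof}

We write $J=K\cup J_\mu$, where $K$ is the union of the components indexed by $\A$.

\begin{lemme}\label{lem:K}
The link $K$ and its complement $X$ have the following properties:
\begin{itemize}
\item[(K1)] $\pi_1(X)=G$, and the elements of $\A$ are meridians of the components;
\item[(K2)] the peripheral subgroup of $K_x$ is $\Lambda\times N$, and that of $K_{e_1}$ maps into $\langle z\rangle\subset\Heis$;
\item[(K3)] the class $\eta\cup\psi$ vanishes on $H_3(X)$.
\end{itemize}
\end{lemme}

\begin{proof}
Property (K1) follows from Lemma \ref{lem:group} by killing $\mu$, and (K2) is read from the table. By Alexander duality, $H_3(X)$ is generated by the boundaries of tubular neighborhoods of the components. On each of them, the map to $G$ factors through the product of a free group with $\Z$, whose third homology vanishes. This gives (K3).
\end{proof}

Consider a simple closed curve on $K_x$ running once along the $z$--handle. The normal circle bundle over this curve is an embedded torus $T\subset S^4\setminus J$. With the obvious base path, $\pi_1(T)$ maps isomorphically onto $N$, so
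\begin{equation}\label{eq:T}
\eta(T)=\pm1 .
\end{equation}
Varying the radius gives an embedding of $T\times[0,3]$ in $S^4\setminus J$, and we set $T_i=T\times\{i\}$. We orient $T_0\cup T_1$ as the boundary of $T\times[0,1]$. Choose an arc $\alpha$ from $J_\mu$ to $T_0$, whose interior misses $J$ and $T\times[0,3]$. Let $\beta$ be a segment $\{\mathrm{pt}\}\times[0,1]$ disjoint from $\alpha$. Let $\beta'$ be an arc in general position which is homotopic in $X$, relative to its endpoints, to $\beta$ followed by a loop representing $e_1$.

\begin{defi}
Let $Y$, resp.\ $Y'$, be the connected surface obtained from $J_\mu\cup T_0\cup T_1$ by tubing along $\alpha$ and $\beta$, resp.\ along $\alpha$ and $\beta'$. We set
\[
L_\Sy=K\cup Y\qquad\text{and}\qquad L'_\Sy=K\cup Y'.
\]
\end{defi}

We parametrize $Y$ and $Y'$ by the same surface, in such a way that the two parametrizations agree outside the second tube. Then $L_\Sy$ and $L'_\Sy$ are embeddings of a surface $M$ which depends only on $p$.

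The tori $T_0$ and $T_1$, tubed along $\beta$, bound the handlebody $(T\setminus\text{disk})\times[0,1]$ in the complement of $J$. So $L_\Sy$ is obtained from $J$ by attaching two more $1$--handles to $J_\mu$. It is therefore ribbon and, as $\mu$ was already central, its group is still $G\times\Z$.

\section{Undecidability of link-homotopy for surface-links}\label{sec:main}

We prove the two nontrivial implications of Theorem \ref{thm:equiv} in turn.

\subsection{From a solution to a link-homotopy}

To pass from $Y$ to $Y'$, one would like to drag the torus $T_1$ once around the loop $e_1$. This becomes possible after circles of double points have been created on $K_x\times I$.

\begin{prop}\label{prop:sufficient}
If $\Sy$ has a solution, then $L_\Sy$ and $L'_\Sy$ are link-homotopic.
\end{prop}

\begin{proof}
Start with $P=S^4\times I$ and $F=L_\Sy\times\mathrm{id}$. Let $W$ be the complement of $F$, and let $\rho\colon\pi_1(W)\to G\times\Z$ be the natural isomorphism. In the first three steps we modify $P$ and $F$ away from the boundary. Throughout, $P$ remains spin, $F$ remains a generic link map defined on $M\times I$, and $\rho$ remains a homomorphism which restricts to the identity on both ends.

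The first two steps are carried out once for each of the two pairs $(r,u)$ of Lemma \ref{lem:arith}\,(1). Note that $u_0=1$ for both pairs, and that the two elements $r$ add up to $e_1$.
\smallskip

\emph{Step 1: creating double points.}
Since $r$ and $t^ur$ are in $\Lambda$, there are disjoint embedded circles $\gamma$ and $\gamma'$ in $K_x\times(0,1)$ with push-offs representing $r$ and $t^ur$, for base paths along which the meridian is $x$. Identify a neighborhood of each circle with the pair $S^1\times(B^4,B^2)$, so that the $S^1$ factor gives this push-off.

Take two embedded $2$--spheres in $S^4$ which meet transversally in two points, and remove a small ball centered at an ordinary point of each. This leaves two disks $\Delta$ and $\Delta'$ in $S^3\times I$, bounded by unknots in the two ends. We remove the neighborhoods of $\gamma$ and $\gamma'$ and glue in $S^1\times(S^3\times I,\Delta\cup\Delta')$, respecting orientations. The source of $F$ is unchanged, since two solid tori have been replaced by $S^1\times\Delta$ and $S^1\times\Delta'$. If the spin structures on the two copies of $S^1\times S^3$ do not match, we first twist the identification along $\gamma'$ by a full rotation in the plane of $B^2$. This does not affect the push-off.

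The first homology of the complement of $F$ in the new piece is free on the $S^1$ factor and the meridians of $\Delta$ and $\Delta'$. We send these to the commuting elements
\[
r,\qquad x\qquad\text{and}\qquad t^{-u}x\,t^{u}=xz^{-1}.
\]
This agrees with $\rho$ on the first gluing region, and agrees with it up to conjugation by $t^u$ on the second. By van Kampen's theorem, $\rho$ extends to the new complement.

Let $U=S^1\times B^4$ be a small neighborhood of one of the two circles of double points, and let $C\subset\p B^4$ be the Clifford torus. For a suitable base path, $\rho$ maps $\pi_1(C)$ isomorphically onto $N$, and maps the first factor of the $3$--torus $S^1\times C\subset W$ to $r$. This $3$--torus bounds in $U$. All later modifications of $P$ take place outside $U$, so it remains null-homologous in $P$.
\smallskip

\emph{Step 2: making $C$ homotopic to $T$.}
Let $C'$ be a copy of $C$ pushed radially out of $U$. Let $T'$ be a copy of $T_j\times\{1\}$ pushed slightly into the interior of $P$, where $j=2$ for the first pair and $j=3$ for the second. Both tori lie in $W$. We frame their normal bundles so that the first vector points back along the direction of the push.

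Remove the neighborhoods $C'\times B^3$ and $T'\times B^3$, and identify their boundaries by a product diffeomorphism. On the first factor, we use the diffeomorphism which is compatible with the two isomorphisms onto $N$. On the second, we use the identity or a reflection fixing the first vector, whichever keeps $P$ oriented. Rotating a framing about its first vector changes the induced spin structure by an arbitrary element of $H^1(T';\Z/2)$, so we can keep $P$ spin. By van Kampen's theorem, $\rho$ extends, sending to $1$ the loop formed by the base paths of $C'$ and $T'$.

We can now move $T_j\times\{1\}$ in $W$ to $C$, then once around $S^1\times C$, and back the way it came. This loop of tori is null-homologous in $P$, and its basepoint describes a loop that $\rho$ maps to $r$.
\smallskip

\emph{Step 3: correcting the track of the basepoint.}
Concatenate the two loops of tori, using the isotopy $T\times[2,3]$. We obtain a map $\theta\colon T\times S^1\to W$ which is null-homologous in $P$, and whose basepoint describes a loop $\ell$ with $\rho(\ell)=e_1$. Represent $\ell e_1^{-1}$, where $e_1$ is taken in $S^4\times\{1\}$, by an embedded circle in $W$. This circle can be pushed radially out of the two neighborhoods $U$, and it misses $\theta$ by general position. After a spin surgery on it, $\ell$ is homotopic to $e_1$ in $W$.
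\smallskip

\emph{Step 4: changing the last component.}
Recall that $W_\mu$ is the complement of the components other than $\mu$. The first coordinate of $\rho$ induces a homomorphism $\rho_\mu\colon\pi_1(W_\mu)\to G$.

Up to homotopy in $X$, the tubes of $Y$ and $Y'$ can be collapsed to their cores, and the two maps then differ only by the arcs $\beta$ and $\beta'$. Slide $T_1$ to $T_2$, drag it along $\theta$ and slide it back, letting the end of $\beta$ follow. This turns $\beta$ into $\beta'$ up to homotopy, so it gives a homotopy in $W_\mu$ from $Y\times\{1\}$ to $Y'\times\{1\}$. Append this homotopy to $Y\times I$, push the result into the interior of $P$ relative to its ends, and make it generic. Substituting it for $Y\times I$, we obtain a generic link map $F'$ with ends $L_\Sy$ and $L'_\Sy$.

By duality, a component of a generic link map is zero in $H_3(P,\p P)$ if and only if its complement has a homomorphism to $\Z$ taking the value $1$ on its meridian. The second coordinate of $\rho$ thus shows that $Y\times I$ is zero in $H_3(P,\p P)$. The class of the new component differs from it by $\pm[\theta]=0$, so the complement of this component also has such a homomorphism. Together with $\rho_\mu$, it defines a homomorphism from the fundamental group of the complement of $F'$ to $G\times\Z$, which is the identity on the group of $L_\Sy$. Proposition \ref{prop:criterion} concludes the proof.
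\end{proof}

\subsection{From a link-homotopy to a solution}

In view of Section \ref{sec:high}, we allow $K$ in the next statement to be any codimension two embedding in $S^m$, $m\ge4$, with properties (K1)--(K3). For any singular extension of $K$, Lemma \ref{lem:retraction} gives a retraction $\rho\colon\pi_1(W)\to G$. We use it to pull back $\eta$ and $\psi$ to $W$. Note that $\psi$ is then the linking number with $F(Z_{e_1})$.

\begin{prop}\label{prop:vanishing}
Let $F\colon Z\to P$ be a singular extension of $K$ such that $H_2(M_a)\to H_2(Z_a)$ is onto for every $a\ne e_1$. If $\Sy$ has no solution, then $\eta\cup\psi$ vanishes on $H_3(W)$.
\end{prop}

\begin{proof}
We show that $\eta\cup\psi$ vanishes on each $H_3(W)_a$.

First let $a=e_1$. The map $\pi_1(W)\to\Heis$ kills $e_1$, so it extends to $\pi_1(W_a)$, and $\eta$ extends to $W_a$. The coboundary of $\psi$ in $H^2(W_a,W)$ is the class dual to $F(Z_a)$. So, for $c\in H_4(W_a,W)$, we have
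\[
\langle\eta\cup\psi,\p c\rangle=\pm\langle F^*\eta,F^!c\rangle .
\]
Since $\pi_1(M_a)\to\pi_1(Z_a)$ is onto, (K2) shows that $\pi_1(Z_a)\to\Heis$ factors through $\langle z\rangle\cong\Z$. Hence $F^*\eta=0$.

Now let $a\neq e_1$. By Lemma \ref{lem:homology} and (K3), it suffices to consider a Clifford $3$--torus $S^1\times C$ of $Z_a$. Let $\lambda\in G$ be the image of its first factor. The torus $C$ is spanned by two conjugates of $a$, on which $\psi$ vanishes. Therefore
\begin{equation}\label{eq:eval}
\langle\eta\cup\psi,S^1\times C\rangle=\pm\,\eta(C)\,\psi(\lambda).
\end{equation}
If $a\notin\{t_0,x\}$, the conjugates of $a$ are trivial in $\Heis$. If $a=t_0$, they lie in $\langle t_0,z\rangle$. In both cases $\eta(C)=0$.

We are left with $a=x$. The $3$--torus lies over a loop of $\widetilde D$, based at a point $q$. There is a second loop of $\widetilde D$ with the same image, based at the other preimage $q'$ of $F(q)$. Join the basepoint of $M_x$ to $q$ and to $q'$ by paths in $Z^\circ$ which meet $\widetilde D$ only at their ends. Pushing them off $F(Z_x)$ gives two base paths $\sigma$ and $\sigma'$ for the $3$--torus.

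With the base path $\sigma$, the meridian of the sheet through $q$ represents $x$. Moreover, $N$ is the normal closure of $x$, so $\rho$ induces a map $\pi_1(W_x)\to G/N$. In $W_x$, the first factor of the $3$--torus comes from $\pi_1(Z_x)$, hence from $\pi_1(M_x)$. By (K2), the element $\lambda$ is thus congruent modulo $N$ to some $r\in\Lambda$.

Let $g=\rho(\sigma'\sigma^{-1})$, and let $t^u$ be its image in $\Z^{p+1}$. We apply the same argument with the base path $\sigma'$. It shows that $g\lambda g^{-1}$ lies in $\Lambda\times N$, which means that $t^ur\in\Lambda$. It also shows that the meridian of the sheet through $q'$, when based by $\sigma$, represents $g^{-1}xg=xz^{-u_0}$. So $\eta(C)=\pm u_0$, and the right-hand side of \eqref{eq:eval} is $\pm u_0\psi(r)$. This is zero by Lemma \ref{lem:arith}\,(2).
\end{proof}

We now return to the links of Section \ref{sec:links}. Let $\widetilde W$ be the infinite cyclic cover of $W$ defined by $\psi$, and let $\tau$ generate its deck group. No handle on $O_\mu$ involves the letter $e_1$, and $\psi$ vanishes on $N$. So the surfaces $O_\mu$, $J_\mu$, $T$, $Y$ and $Y'$, which all lie in $X$, lift to $\widetilde W$, and so does the union of $O_\mu$ with its solid handles. For suitable choices of $\tau$ and of the lifts, we thus have in $H_2(\widetilde W)$
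\begin{equation}\label{eq:lifts}
[\widetilde Y]=[\widetilde O_\mu]\qquad\text{and}\qquad[\widetilde Y']=[\widetilde O_\mu]\pm(\tau-1)[\widetilde T].
\end{equation}

\begin{lemme}\label{lem:wang}
If $[\widetilde O_\mu]=[\widetilde Y']=0$ in $H_2(\widetilde W)$, then $\eta\cup\psi$ does not vanish on $H_3(W)$.
\end{lemme}

\begin{proof}
We use the exact sequence of an infinite cyclic cover \cite{MilnorCyclic},
\[
H_3(W)\longrightarrow H_2(\widetilde W)\xrightarrow{\ \tau-1\ }H_2(\widetilde W).
\]
The first map, followed by the projection to $H_2(W)$, is the cap product with $\pm\psi$. By \eqref{eq:lifts}, we have $(\tau-1)[\widetilde T]=0$. So there is $c\in H_3(W)$ such that $\psi\cap c=\pm[T]$, and $\langle\eta\cup\psi,c\rangle=\pm1$ by \eqref{eq:T}.
\end{proof}

To make $O_\mu$ null-homotopic, we use the following cobordism. Let $K^-$ be the link obtained from $K$ by omitting the $\mu$--handle on $O_{e_1}$. Attaching this handle defines an embedded cobordism from $K^-$ to $K$ in $S^4\times[-1,0]$, which we call the \emph{cap}. It is a product on all components but $K_{e_1}$, where it is obtained from $K_{e_1}\times I$ by adding a $2$--handle. The cap is disjoint from $O_\mu\times[-1,0]$. As no handle of $K^-$ involves the letter $\mu$, the sphere $O_\mu$ bounds a ball in $S^4\setminus K^-$. Hence $O_\mu$ is null-homotopic in the complement of the cap.

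\begin{prop}\label{prop:necessary}
If $L'_\Sy$ is homotopically slice, then $\Sy$ has a solution.
\end{prop}

\begin{proof}
Take disjoint singular handlebodies in $B^5$ bounded by $L'_\Sy$. We may assume that they are products near $S^4$, and that those bounded by $K$ are generic. Add an outer collar $S^4\times[-1,0]$ to $B^5$, and glue the cap to the handlebodies bounded by $K$. This is a singular extension of $K$. For $a\ne e_1$, the component $Z_a$ is a handlebody, so $H_2(Z_a)=0$.

In the complement $W$, the sphere $O_\mu$ is null-homotopic and $Y'$ bounds a singular handlebody. The fundamental group of this handlebody is generated by that of its boundary, so it lifts to $\widetilde W$. Thus $[\widetilde O_\mu]=[\widetilde Y']=0$, and the result follows from Lemma \ref{lem:wang} and Proposition \ref{prop:vanishing}.
\end{proof}

\subsection{Undecidability}

\begin{theo}\label{thm:equiv}
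For any system $\Sy$, the following are equivalent:
\begin{enumerate}
\item $\Sy$ has a solution;
\item $L'_\Sy$ is link-homotopic to $L_\Sy$;
\item $L'_\Sy$ is link-homotopic to a ribbon surface-link;
\item $L'_\Sy$ is homotopically slice.
\end{enumerate}
\end{theo}

\begin{proof}
Proposition \ref{prop:sufficient} gives $(1)\Rightarrow(2)$. Since $L_\Sy$ is ribbon, we have $(2)\Rightarrow(3)$, and $(3)\Rightarrow(4)$ was noted in Section \ref{sec:ribbon}; both hold whether or not reparametrizations are allowed. Proposition \ref{prop:necessary} gives $(4)\Rightarrow(1)$.
\end{proof}

The links $L_\Sy$ and $L'_\Sy$ are computable from $\Sy$, and their source depends only on the number of variables. Combining Theorems \ref{thm:H10} and \ref{thm:equiv}, we get our main result.

\begin{theo}\label{thm:undec}
There is a closed oriented surface $M$ for which neither of the following can be decided by an algorithm:
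\begin{itemize}
\item whether two given embeddings of $M$ in $S^4$ are link-homotopic;
\item whether a given embedding of $M$ in $S^4$ is link-homotopic to a ribbon one.
\end{itemize}
\end{theo}

The construction also limits what infinite families of invariants can detect.

\begin{cor}\label{cor:inv}
Let $(I_k)_{k\ge1}$ be link-homotopy invariants of surface-links. Suppose that an algorithm decides, given $k$, $L$ and $L'$, whether $I_k(L)=I_k(L')$. Then there are surface-links $L$ and $L'$ such that $I_k(L)=I_k(L')$ for all $k$, while $L$ is ribbon and $L'$ is not link-homotopic to any ribbon surface-link.
\end{cor}

\begin{proof}
Otherwise, by Theorem \ref{thm:equiv}, a system $\Sy$ would have no solution if and only if $I_k(L_\Sy)\ne I_k(L'_\Sy)$ for some $k$. Searching simultaneously for a solution and for such a $k$ would contradict Theorem \ref{thm:H10}.
\end{proof}

\section{Undecidability in higher dimensions}\label{sec:high}

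Let $m\ge5$. We may assume that all objects of Section \ref{sec:links} lie in the interior of a ball $B^4\subset S^4$. Write
\[
S^m=(B^4\times S^{m-4})\cup(S^3\times B^{m-3}),
\]
and identify $B^4$ with a slice $B^4\times\{*\}$. Let $K^m=K\times S^{m-4}$ be the spin of $K$, and let $X^m$ be its complement.

\begin{lemme}\label{lem:spin}
The embedding $K^m$ has properties (K1)--(K3).
\end{lemme}

\begin{proof}
Project the first piece of $S^m$ to $B^4$, and collapse $\p B^4$ and the second piece to a point. This defines a map $X^m\to X$, which is an isomorphism on $\pi_1$ by van Kampen's theorem. It preserves meridians and peripheral subgroups; for $m=5$, note that the circle of the spinning is null-homotopic in $X^m$. The three properties thus follow from Lemma \ref{lem:K}.
\end{proof}

We do not spin the last component. The surfaces $Y$ and $Y'$ in $B^4\times\{*\}$ have trivial normal bundles of rank $m-2$ in $S^m$. So they have small thickenings $Y\times B^{m-3}$ and $Y'\times B^{m-3}$ in $X^m$, and we set
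\[
L^m_\Sy=K^m\cup\p(Y\times B^{m-3})\qquad\text{and}\qquad L'^{\,m}_\Sy=K^m\cup\p(Y'\times B^{m-3}).
\]
These are embeddings of $M\times S^{m-4}$ in $S^m$. Their last components are homotopic in $X^m$ to the projections onto $Y$ and $Y'$.

\begin{prop}\label{prop:high}
If $\Sy$ has a solution, then $L^m_\Sy$ and $L'^{\,m}_\Sy$ are link-homotopic. Conversely, if they are link-homotopic, possibly after reparametrization, then $\Sy$ has a solution.
\end{prop}

\begin{proof}
A solution gives a link-homotopy from $L_\Sy$ to $L'_\Sy$. By general position, it can be assumed to take place in the interior of $B^4$. Spin the components indexed by $\A$, and let the last component move inside $B^4\times\{*\}$. This yields a link-homotopy from $L^m_\Sy$ to $L'^{\,m}_\Sy$.

Conversely, consider the trace in $S^m\times I$ of a link-homotopy from $L'^{\,m}_\Sy$, at level $0$, to a reparametrization of $L^m_\Sy$, at level $1$. Make the components indexed by $\A$ generic. Glue to them the spin of the cap in $S^m\times[-1,0]$, and an upside-down copy of it in $S^m\times[1,2]$. This is a singular extension of $K^m$, in which $Z_a$ is a product for $a\ne e_1$. Let $W$ be its complement.

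Thanks to the two caps, $O_\mu$ is null-homotopic in $W$ both at level $0$ and at level $1$. As $\psi$ is a linking number, the equalities \eqref{eq:lifts} hold at both levels. In particular, the lifts of $Y\times\{1\}$ are null-homologous in $\widetilde W$. Now restrict the homotopy of the last component to $M_\mu\times\{\mathrm{pt}\}$. It shows that $Y'\times\{0\}$ is homotopic in $W$ to a map with image in the surface $Y\times\{1\}$. So a lift of $Y'\times\{0\}$ is homologous to a multiple of a lift of $Y\times\{1\}$, hence to zero.

The proof of Lemma \ref{lem:wang} applies unchanged, and shows that $\eta\cup\psi$ does not vanish on $H_3(W)$. By Lemma \ref{lem:spin} and Proposition \ref{prop:vanishing}, the system $\Sy$ has a solution.
\end{proof}

Together with Theorem \ref{thm:H10}, and with Theorem \ref{thm:undec} for $m=4$, this gives the following.

\begin{theo}\label{thm:high}
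For every $m\ge 4$, there is a closed oriented $(m-2)$--manifold whose embeddings in $S^m$ cannot be compared up to link-homotopy by any algorithm.
\end{theo}

\begin{remarque}
In view of \cite{HL}, for $m\ge3$, link-homotopy of closed oriented codimension two submanifolds of $S^m$ is decidable if and only if $m=3$. This matches the mechanism above: $m=3$ is the only case where a generic link-homotopy has isolated double points, and hence no loop of double points on which an equation could be imposed.
\end{remarque}

\end{document}
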